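\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}

\providecommand{\N}{\mathbb{N}}
\providecommand{\R}{\mathbb{R}}
\providecommand{\C}{\mathbb{C}}
\providecommand{\eps}{\varepsilon}
\providecommand{\ov}{\overline}
\providecommand{\bu}{\mathbf{u}}
\providecommand{\fa}{\mathfrak{a}}
\providecommand{\mean}[1]{\langle #1\rangle}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ai}{Ai}

\begin{document}
\allowdisplaybreaks

\title{Secondary bifurcation from Taylor vortices to wavy vortices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Taylor vortices of short axial period become unstable to wavy perturbations, for every radius ratio and every azimuthal wavenumber. For all but countably many such periods, non-axisymmetric rotating waves bifurcate from them. The result concerns the full Navier--Stokes equations with no-slip walls, includes an outer cylinder at rest, and uses no numerical computation.
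\end{abstract}

\maketitle

\section{Introduction}

We study the second transition of a viscous fluid between two rotating coaxial cylinders. In cylindrical coordinates and suitable units the flow solves
\begin{equation}\label{NS}
\begin{gathered}
\bu_t+(\bu\cdot\nabla)\bu+\nabla \Pi=\Delta\bu,\qquad \nabla\cdot\bu=0\qquad\text{for }1<r<1/\eta,\\
\bu=R\,e_\theta\ \text{ at }r=1,\qquad \bu=\mu R\eta^{-1}e_\theta\ \text{ at }r=1/\eta,
\end{gathered}
\end{equation}
with $\bu$ and $\Pi$ of period $2\pi/k$ in $z$. Here $\eta\in(0,1)$ is the radius ratio, $\mu$ the ratio of the angular velocities and $R>0$ the Reynolds number. There is an explicit solution, the Couette flow
\[
R\,\omega(r)\,r\,e_\theta,\qquad \omega(r)=-\alpha+\frac{1+\alpha}{r^2},\qquad \alpha=\frac{\eta^2-\mu}{1-\eta^2}.
\]
As $R$ grows, it gives way to steady axisymmetric cells, the Taylor vortices \cite{Tay}. These are in turn replaced by wavy vortices, whose boundaries undulate and travel around the axis \cite{Col}.

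\medskip

The existence of Taylor vortices was proved by Velte \cite{Vel} and Yudovich \cite{Yud}. The second transition is harder, because the Taylor vortices are not explicit and the relevant eigenvalues are not real. Davey, DiPrima and Stuart \cite{DDS} located it by amplitude expansions, and Jones \cite{Jon} by direct computation. The centre manifold theory in the book of Chossat and Iooss \cite{CI} yields wavy vortices near points where two modes of the Couette flow are critical together; these points and the relevant coefficients are found numerically. Recently Bian, Grenier, Iooss and Yang \cite{BGIY1,BGIY2} treated the small-gap limit by an amplitude equation, in which wavy vortices branch off the Couette flow. See also \cite{BGH} on the distance between observed and proved flows. To our knowledge it has remained open to prove, without spectral hypotheses or numerical input, that non-axisymmetric flows bifurcate from the Taylor vortices of \eqref{NS}.

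\medskip

Our main result (Theorem~\ref{main}) proves this for all $\eta\in(0,1)$ and $-3<\mu<\eta^2$, provided $k$ is large and avoids a countable set. The inequality $\mu<\eta^2$ is Rayleigh's condition for centrifugal instability. We do not treat the critical wavenumber selected in experiments, and we make no claim on the stability of the new solutions.

\medskip

The limit $k\to\infty$ has a large formal literature. The reduction of short vortices to one harmonic and a mean flow, and the role of the second Painlev\'e equation, go back to Hall and Lakin \cite{HL}; see Denier \cite{Den} for the Taylor problem. Hall and Seddougui \cite{HS} derived a pair of ordinary differential equations for wavy modes at the edge of G\"ortler vortices, which was studied numerically there and in \cite{BS}. Our limit problem is of the same kind, but is posed at the wall. We justify it rigorously and prove by hand that it has an unstable eigenvalue. The mechanism is the tilting instability known from convection \cite{HK}: a mean flow tilts the cells, and their Reynolds stress reinforces the mean flow. We then compare two points of the symmetric branch in a space with less symmetry. For real eigenvalues and the Leray--Schauder index, this way of detecting secondary bifurcation is used by Mandel \cite{Man}.

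\medskip

Section~\ref{sec:abstract} contains the abstract bifurcation theorem. In Section~\ref{sec:main} we describe the limit problem and derive the main result from two approximation statements, which are proved in Section~\ref{sec:limit}. The abstract theorem is proved in Appendix~A and the instability of the limit problem in Appendix~B.

\section{On the bifurcation of rotating waves}\label{sec:abstract}

Let $X\subset Z$ be real Hilbert spaces with compact dense embedding, on which the circle acts orthogonally and strongly continuously, with generator $\partial\in\mathcal L(X,Z)$. Write $Z=\bigoplus_{j\ge0}Z_j$, where $Z_0$ is the fixed space and, for $j\geq 1$, $Z_j$ is a complex space on which $\partial=ij$. Rotating waves of $\dot x=F(\rho,x)$ are solutions of
\begin{equation}\label{RW}
F(\rho,x)+c\,\partial x=0,\qquad c\in\R.
\end{equation}
We make the following assumptions on an interval $J=[\rho_-,\rho_+]$.
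\begin{itemize}
\item[(A1)] $F$ is a smooth equivariant map from a neighbourhood of $J\times\{0\}$ in $\R\times X$ to $Z$, with $F(\rho,0)=0$. The operators $F_x(\rho,0)+c\partial$ in $Z$ have nonempty resolvent set. We denote by $L_j(\rho)$ the part of $F_x(\rho,0)$ in $Z_j$.
\item[(A2)] $L_0(\rho)$ is invertible for $\rho\in J$. For each odd $j$, the eigenvalues of $L_j(\rho)$ with nonnegative real part are bounded uniformly in $\rho\in J$, and only finitely many $\rho\in J$ give an eigenvalue on $i\R$.
\end{itemize}

\begin{thm}\label{abstract}
Assume (A1), (A2). Suppose that all eigenvalues of $L_1(\rho_-)$ have negative real part and that $L_1(\rho_+)$ has an eigenvalue with positive real part. Then there is $(\rho_*,c_*)\in(\rho_-,\rho_+)\times\R$ such that $-ic_*$ is an eigenvalue of $L_1(\rho_*)$ and $(\rho_*,c_*,0)$ is a limit of solutions $(\rho,c,x)$ of \eqref{RW} with $x\notin Z_0$.
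\end{thm}

This is a variant of the topological Hopf theorems of Alexander and Yorke \cite{AY} and of Ize, see \cite{IV}. It requires neither simplicity nor transversality. We prove it in Appendix~A because we need a version without any assumption on the even modes $j\ge2$. In our application these contain the planar perturbations at high Reynolds number, which we do not control.

\section{Symmetry breaking along the branch of Taylor vortices}\label{sec:main}

Fix $\eta\in(0,1)$ and $-3<\mu<\eta^2$, so that $\alpha>0$. We replace $R$ by a parameter $\rho$ through
\begin{equation}\label{rho}
R=\frac{1}{2\sqrt\alpha}\Big(k^2+\frac{\rho}{2\delta^2}\Big),\qquad \delta=\big(2(1+\alpha)k^2\big)^{-1/3}.
\end{equation}
A field belongs to the \emph{Taylor class} if it is axisymmetric, $u_r,u_\theta$ are even in $z$ and $u_z$ is odd. A \emph{wavy perturbation of wavenumber $n\geq 1$} is proportional to $e^{in\theta}$ and has the opposite parities. The symmetry of wavy vortices with $m$ waves is the glide reflection
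\[
(\mathcal G_m\bu)(r,\theta,z)=(u_r,u_\theta,-u_z)(r,\theta+\pi/m,-z).
\]
Eigenvalues will always refer to the time $\tau=t/\delta^2$ and the angle $\theta-Rt$. This does not affect the sign of their real parts.

\medskip

We now introduce the limit problems. Let $H$ be the space of $A\in H_0^1(0,\infty)$ with $\|A\|_H^2=\int|A'|^2+y|A|^2\,dy<\infty$. It embeds compactly into $L^2\cap L^\infty$. Let $\rho_0>0$ be the lowest eigenvalue of $-3\partial_y^2+y$, with $L^2$-normalized eigenfunction $\varphi>0$. For $\rho>\rho_0$ the logistic equation
\begin{equation}\label{V}
3V''+\big(\rho-y-\tfrac12V^2\big)V=0
\end{equation}
has exactly one positive solution $V_\rho\in H$. Existence follows by minimization. Uniqueness, and comparison with sub- and supersolutions, follow from the usual Picone argument \cite{BO}. Since $V_\rho$ is the ground state of $-3\partial_y^2+y-\rho+\frac12V_\rho^2$, the linearization $-3\partial_y^2+y-\rho+\frac32V_\rho^2$ is positive definite. Hence $V_\rho$ is smooth in $\rho$ with $\partial_\rho V_\rho>0$. Testing \eqref{V} with $V_\rho$ shows $V_\rho\to0$ in $H$ as $\rho\downarrow\rho_0$, so this is the curve that bifurcates from the simple eigenvalue $\rho_0$.

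For $a>0$ and $V=V_\rho$, the limit of the wavy eigenvalue problem is
\begin{equation}\label{W}
\begin{aligned}
2(\lambda-iay)B&=3B''+\big(\rho-y-\tfrac12V^2\big)B+2VU, && B\in H,\\
(\lambda-iay)U&=U''-\tfrac12(VB'-V'B)', && U(0)=0,\ U'\in L^2 .
\end{aligned}
\end{equation}
For $\Real\lambda\ge0$ the second equation has a unique solution $U=U[\lambda,B]$, and
\begin{equation}\label{Ubound}
y^{-1/2}|U(y)|\le\|U'\|_2\le C\|V\|_H\|B\|_H .
\end{equation}
Indeed, the Dirichlet problems on bounded intervals satisfy this estimate, which gives existence. A nonzero homogeneous solution would have $(\Real U'\ov U)'\ge|U'|^2$, so $|U|^2$ would grow at least linearly, contrary to $U'\in L^2$. By uniqueness, $U[\lambda,B]$ converges locally uniformly if $\lambda$ converges and $B$ converges weakly. So by dominated convergence
\begin{equation}\label{N}
N(\lambda)B=\big(\rho-2\lambda-\tfrac12V^2\big)B+2V\,U[\lambda,B]
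\end{equation}
defines compact operators $H\to L^2$ that are norm continuous for $\Real\lambda\ge0$ and holomorphic for $\Real\lambda>0$.

\begin{lem}\label{limitspec}
Let $a>0$.
\begin{itemize}
\item[(i)] If $\rho-\rho_0>0$ is small, \eqref{W} has no nontrivial solution with $\Real\lambda\ge0$.
\item[(ii)] If $\rho$ is large, \eqref{W} has a nontrivial solution with $\lambda=(\sqrt6-2)^2\rho+O(1)$.
\end{itemize}
\end{lem}

\begin{proof}
Part (ii) is proved in Appendix~B. If (i) fails, take solutions with $\|B\|_2=1$ and $\Real\lambda\geq0$ along a sequence $\rho\downarrow\rho_0$. Testing the first equation with $B$ and using \eqref{Ubound} gives
\[
2\lambda+\int 3|B'|^2+(1-2ia)y|B|^2\,dy=\rho_0+o(1)\|B\|_H .
\]
The real part shows that $B$ is bounded in $H$ and is a minimizing sequence for $\rho_0$. So $\lambda$ is bounded, and a subsequence of $B$ converges to a nonzero multiple of $\varphi$. In the limit the first equation reads $(\lambda-iay)\varphi=0$, which is impossible.
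\end{proof}

The next two statements, proved in Section~\ref{sec:limit}, relate these problems to \eqref{NS}.

\begin{prop}\label{primary}
Let $I\subset(\rho_0,\infty)$ be a compact interval. For all large $k$ there is an arc of steady solutions in the Taylor class, of minimal axial period $2\pi/k$, with the following properties.
\begin{itemize}
\item[(i)] It leaves the Couette flow at $\rho=\rho_0+o(1)$. This corresponds to the smallest $R>0$ at which the Couette flow is degenerate in the Taylor class.
\item[(ii)] It contains solutions $\bu(k,\rho)$, $\rho\in I$, that are nondegenerate in the Taylor class and real-analytic in $(k,\rho)$ as functions of $(r,kz)$.
\end{itemize}
The families belonging to two intervals agree on their intersection for large $k$.
\end{prop}

Let $\mathcal L_n(k,\rho)$ be the linearization of \eqref{NS} at $\bu(k,\rho)$, restricted to wavy perturbations of wavenumber $n$.

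\begin{prop}\label{spectrum}
Fix $n\ge1$ and $\rho>\rho_0$, and let $a=n/(2\sqrt\alpha)$. If \eqref{W} has no eigenvalue with $\Real\lambda\ge0$, then neither has $\mathcal L_n(k,\rho)$ for large $k$. If \eqref{W} has an eigenvalue with $\Real\lambda>0$, then so has $\mathcal L_n(k,\rho)$ for large $k$. Moreover, the eigenvalues of $\mathcal L_n(k,\rho)$ with $\Real\lambda\ge0$ stay bounded as $k\to\infty$, locally uniformly in $\rho$.
\end{prop}

We can now state and prove the main result.

\begin{thm}\label{main}
Let $0<\eta<1$, $-3<\mu<\eta^2$ and $m\in\N$. There are numbers $\rho_+>\rho_->\rho_0$ and $k_0>0$ such that for $k>k_0$ the primary branch contains the Taylor vortices $\bu(k,\rho)$, $\rho_-\le\rho\le\rho_+$, and the following holds.
\begin{itemize}
\item[(i)] With respect to wavy perturbations of wavenumber $m$, the flow $\bu(k,\rho_-)$ is linearly stable and $\bu(k,\rho_+)$ is linearly unstable.
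\item[(ii)] For all but countably many $k>k_0$ there is $\rho_*\in(\rho_-,\rho_+)$ and a sequence of solutions
\[
\bu_l(r,\theta-\Omega_lt,z)
\]
of \eqref{NS}, with parameters $\rho_l\to\rho_*$, that are $\mathcal G_m$-invariant, are not axisymmetric, and converge to $\bu(k,\rho_*)$ in $H^2$. Their angular speeds are $\Omega_l=R\,(1+O(k^{-2/3}))$, so they are time-periodic and not steady.
\end{itemize}
\end{thm}

\begin{proof}
Choose $\rho_\pm$ by Lemma~\ref{limitspec} for $a=m/(2\sqrt\alpha)$, and an open interval $I\Subset(\rho_0,\infty)$ containing $J=[\rho_-,\rho_+]$. Propositions~\ref{primary} and~\ref{spectrum} give $k_0$ and (i).

For (ii) we first show that, for each $n\geq1$ and all $k>k_0$ outside a discrete set, $\mathcal L_n(k,\rho)$ has an imaginary eigenvalue for only finitely many $\rho\in J$. Choose an open interval $I_n\Subset(\rho_0,\infty)$ that contains $I$ and a point covered by Lemma~\ref{limitspec}~(i) for $a=n/(2\sqrt\alpha)$. If $k_n$ is large, $\mathcal L_n$ is an analytic family of sectorial operators with compact resolvent on the connected open set
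\[
\mathcal P=\big((k_0,\infty)\times I\big)\cup\big((k_n,\infty)\times I_n\big).
\]
Let $\mathcal Z\subset\mathcal P$ be the set where $\mathcal L_n$ has eigenvalues $\lambda,\lambda'$, possibly equal, with $\lambda+\ov{\lambda'}=0$. Locally in $\mathcal P$ the real parts of the eigenvalues are bounded above, so all such pairs lie inside a fixed contour in the resolvent set. Let $\chi$ be the characteristic polynomial of the enclosed part of the operator. Then $\mathcal Z$ is locally the zero set of the resultant of $\chi(\lambda)$ and $\ov{\chi(-\ov\lambda)}$, which is real-analytic in $(k,\rho)$.

By Proposition~\ref{spectrum} there is a point of $\mathcal P$ at which all eigenvalues have negative real part. So $\mathcal Z\ne\mathcal P$, and by the identity theorem $\mathcal Z$ has no interior. If $\mathcal Z$ meets $\{k\}\times J$ in infinitely many points, it contains $\{k\}\times I$. Such $k$ cannot accumulate in $(k_0,\infty)$, since $\mathcal Z$ would then have interior points. This proves the claim.

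Now let $k$ avoid these discrete sets for all $n$. Let $Z$ be the space of $\mathcal G_m$-invariant solenoidal $L^2$ fields on a period cell, tangent to the walls, and let $X=Z\cap H^2\cap H_0^1$. The circle acts by rotations, with $\partial=m^{-1}\partial_\theta$. Let $\dot x=F(\rho,x)$ be the equation for $x=\bu-\bu(k,\rho)$. Then (A1) holds, $Z_0$ is the Taylor class, and $L_j=\mathcal L_{jm}$ for odd $j$. So (A2) follows from Proposition~\ref{primary}, sectoriality and the claim, and Theorem~\ref{abstract} gives the solutions. Their angular speed is $R+c/(m\delta^2)$, and $c_*=O(1)$ by Proposition~\ref{spectrum}.
\end{proof}

Unless a higher harmonic $jm$ is neutral at exactly the same Reynolds number and wave speed, the space $E$ in Appendix~A equals $E_1$. The solutions then have exactly $m$ waves and are not symmetric under $z\mapsto-z$. We do not exclude such a resonance, in which case they might have additional discrete symmetries. Taking $k=2\pi N/\Lambda$ with $N\to\infty$, we also see that for all but countably many prescribed axial periods $\Lambda$ there are such bifurcations at arbitrarily large Reynolds numbers.

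\section{The short-wave limit}\label{sec:limit}

\subsection*{Scaling}

Put $\eps=1/(k\delta)$, so that $\delta=\eps^2/(2(1+\alpha))$ and $\eps\to0$ as $k\to\infty$. Let $r=1+\delta y$ with $0<y<y_*=(\eta^{-1}-1)/\delta$, let $\zeta=kz$, and rename $\theta-Rt$ as $\theta$. Write the deviation from the Couette flow as $\delta^{-1}(u,\sqrt\alpha\,v,\eps w)$, with pressure $\delta^{-2}p$. Then \eqref{NS} becomes
\begin{equation}\label{scaled}
\begin{aligned}
(\mathcal A+\mathcal D)u-T\omega v+p_y&=\frac{\delta\alpha v^2}{r}-\frac{\delta^2}{r^2}\big(u+2\sqrt\alpha\,v_\theta\big),\\
(\mathcal A+\mathcal D)v-Tu+\frac{\delta p_\theta}{\sqrt\alpha\,r}&=-\frac{\delta uv}{r}-\frac{\delta^2}{r^2}\Big(v-\frac{2u_\theta}{\sqrt\alpha}\Big),\\
(\mathcal A+\mathcal D)w+\eps^{-2}p_\zeta&=0,\\
r^{-1}(ru)_y+\delta\sqrt\alpha\,r^{-1}v_\theta+w_\zeta&=0,
\end{aligned}
\end{equation}
with zero boundary values. Here $T=\eps^{-2}+\rho/2$, $\kappa=\eps^2T/(2\sqrt\alpha)$ and
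\begin{gather*}
\mathcal A=\partial_\tau-\kappa Y\partial_\theta-r^{-1}\partial_yr\partial_y-\eps^{-2}\partial_\zeta^2-\delta^2r^{-2}\partial_\theta^2,\\
\mathcal D=u\partial_y+w\partial_\zeta+\delta\sqrt\alpha\,r^{-1}v\partial_\theta,\qquad
Y=\frac{1-\omega}{\eps^2}=\frac{1+r}{2r^2}\,y .
\end{gather*}
We have $\eta^2y\le Y\le y$ and $\eps^2Y\le1-\mu<4$. Also $r\to1$, $\omega\to1$ and $Y\to y$ locally uniformly. We write $\mean f$ for the mean in $\zeta$ and $\iint f=\pi^{-1}\int_0^{y_*}\!\int_0^{2\pi}f\,r\,d\zeta\,dy$. Functions are extended by zero to $y>y_*$. Constants are independent of $\eps$.

\subsection*{Function spaces and the principal part}

Fix $n\ge0$ and put $a=n/(2\sqrt\alpha)$. Let $e=\cos\zeta$ if $n=0$ and $e=\sin\zeta$ if $n\ge1$. Let $H^n_\eps$ consist of the pairs $q=(u,v)$ with zero mean and the parity of $e$, real if $n=0$, such that $u$, $v$ and
\[
w=-\partial_\zeta^{-1}\big(r^{-1}(ru)_y+in\delta\sqrt\alpha\,r^{-1}v\big),\qquad \mean w=0,
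\]
belong to $H^1$ and vanish at $y=0,y_*$. The norm is given by
\begin{gather*}
\|q\|^2=\iint|u_y|^2+|v_y|^2+\eps^2|w_y|^2+y(|u|^2+|v|^2)\ +\ \mathfrak s(q,q),\\
\mathfrak s(q,\tilde q)=\eps^{-2}\iint u_\zeta\ov{\tilde u_\zeta}+v_\zeta\ov{\tilde v_\zeta}-v\ov{\tilde u}-u\ov{\tilde v}.
\end{gather*}
Let $Pq=2\mean{ue}$. Expanding in Fourier series in $\zeta$ gives
\begin{equation}\label{sing}
\mathfrak s(q,q)\ge\eps^{-2}\iint|u-v|^2,\qquad
\|u-ePq\|_{L^2_yH^1_\zeta}+\|v-ePq\|_{L^2_yH^1_\zeta}\le C\eps\|q\|.
\end{equation}
Together with $y\le C\eps^{-2}$, this shows that $\|q\|$ controls $Pq$ in $H$, $u$ and $v$ in $H^1$, $w$ in $L^2_yH^1_\zeta$, and $\sqrt y\,u_\zeta$, $\sqrt y\,v_\zeta$ in $L^2$.

For a test element $\tilde q=(\tilde u,\tilde v)$ we define $\tilde w$ by the same formula as $w$, but with $1/\sqrt\alpha$ in place of $\sqrt\alpha$. This changes it by $O(\delta)r^{-1}\partial_\zeta^{-1}\tilde v$. Testing the first three equations of \eqref{scaled} with $(\tilde u,\tilde v,\eps^2\tilde w)$ then removes the pressure, and gives an equivalent weak form of their mean-free part. Its principal part is
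\begin{align*}
\fa_\eps(q,\tilde q)=\mathfrak s(q,\tilde q)+\iint\Big[&u_y\ov{\tilde u_y}+v_y\ov{\tilde v_y}+w_\zeta\ov{\tilde w_\zeta}+\eps^2w_y\ov{\tilde w_y}+Yv\ov{\tilde u}\\
&-iaY\big(u\ov{\tilde u}+v\ov{\tilde v}+\eps^2w\ov{\tilde w}\big)\Big].
\end{align*}
We compare it with $\fa_0(A,\tilde A)=\int3A'\ov{\tilde A'}+(1-2ia)yA\ov{\tilde A}\,dy$ on $H$. Define solution operators by
\[
\fa_\eps(S_\eps f,\tilde q)=\int f\,\ov{P\tilde q}\,dy,\qquad \fa_0(S_0f,\tilde A)=\int f\ov{\tilde A}\,dy .
\]

\begin{lem}\label{linear}
For small $\eps$ the forms $\fa_\eps$ are uniformly bounded and $\Real\fa_\eps(q,q)\ge c\|q\|^2$. The operators $S_\eps$ are uniformly bounded, and $PS_\eps\to S_0$ in $\mathcal L(L^2,H)$.
\end{lem}

\begin{proof}
Boundedness follows from the preceding remarks. In $\fa_\eps(q,q)$ we may replace $\tilde w$ by $w$ at the cost of $O(\delta)\|q\|^2$. Moreover, by \eqref{sing},
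\[
\Real\iint Yv\ov u=\frac14\iint Y\big(|u+v|^2-|u-v|^2\big)\ge\frac14\iint Y|u+v|^2-\frac{1-\mu}{4}\,\mathfrak s(q,q).
\]
Since $\mu>-3$ and $\iint y|u-v|^2\le C\mathfrak s(q,q)$, coercivity follows.

For $A\in C_c^\infty(0,\infty)$ put $q_A=(Ae,Ae)$. Then $\mathfrak s(q_A,\cdot)=0$. In the other terms we move the derivatives onto $A$ and use \eqref{sing}, which gives
\[
\fa_\eps(q_A,\tilde q)=\fa_0(A,P\tilde q)+o(1)\|\tilde q\| .
\]
Hence $\fa_\eps(S_\eps f-q_A,\tilde q)=\fa_0(S_0f-A,P\tilde q)+o(1)\|\tilde q\|$ for $f\in H'$. By coercivity, $\limsup\|PS_\eps f-A\|_H\le C\|S_0f-A\|_H$. By density, $PS_\eps\to S_0$ pointwise on $H'$, and so uniformly on the unit ball of $L^2$, which is compact in $H'$.
\end{proof}

\subsection*{Negligible terms}

Let $q\in H^n_\eps$ be bounded along a sequence $\eps\to0$. After passing to a subsequence, $Pq\rightharpoonup A$ in $H$. By \eqref{sing}, the $H^1$ bound and interpolation,
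\begin{equation}\label{conv}
\begin{gathered}
u,v\to Ae\quad\text{in }L^2_yH^1_\zeta\cap L^4\cap L^\infty_yL^2_\zeta,\\
u_y,v_y\rightharpoonup A'e\quad\text{in }L^2,\qquad w\rightharpoonup A'e_\zeta\quad\text{in }L^2_yH^1_\zeta .
\end{gathered}
\end{equation}
The same holds for test elements. We call a family of forms \emph{negligible} if it tends to zero along all bounded sequences of arguments, that is, uniformly on bounded sets.

By \eqref{conv}, the linear terms of \eqref{scaled} for a mean-free field proportional to $e^{\lambda\tau+in\theta}$ contribute
\begin{equation}\label{linpart}
\fa_\eps(q,\tilde q)+\lambda M(q,\tilde q)-\rho\int Pq\,\ov{P\tilde q}\,dy,\qquad
M(q,\tilde q)=\iint u\ov{\tilde u}+v\ov{\tilde v}+\eps^2w\ov{\tilde w},
\end{equation}
up to a negligible form that does not depend on $\lambda$. The difference between $M$ and $2\int Pq\,\ov{P\tilde q}\,dy$ is negligible too. The interaction of two mean-free fields is
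\[
b(q_1,q_2,\tilde q)=\iint\Big(\mathcal D_1u_2-\frac{\delta\alpha v_1v_2}{r}\Big)\ov{\tilde u}+\Big(\mathcal D_1v_2+\frac{\delta v_1u_2}{r}\Big)\ov{\tilde v}+\eps^2(\mathcal D_1w_2)\ov{\tilde w},
\]
where $\mathcal D_1$ is formed with $q_1$.

\begin{lem}\label{trilinear}
For fixed azimuthal wavenumbers of its three arguments, $b$ is negligible.
\end{lem}

\begin{proof}
The terms containing $\delta$ are $O(\delta)$. Since $H^1_\zeta\subset L^\infty_\zeta$, the convergences \eqref{conv} allow us to pass to the limit in $\iint u_1\partial_yu_2\,\ov{\tilde u}$ and $\iint w_1\partial_\zeta u_2\,\ov{\tilde u}$, and likewise for $v_2,\tilde v$. The limits vanish, because a product of three first harmonics has mean zero. Finally $\|w_y\|_2\le C/\eps$ and $\|\tilde w\|_{L^\infty_yL^2_\zeta}\le C\eps^{-1/2}$, so that
\begin{align*}
\eps^2\Big|\iint u_1\partial_yw_2\,\ov{\tilde w}\Big|&\le C\eps^2\|u_1\|_{L^\infty_yL^2_\zeta}\|\partial_yw_2\|_2\|\tilde w\|_{L^2_yL^\infty_\zeta}\le C\eps,\\
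\eps^2\Big|\iint w_1\partial_\zeta w_2\,\ov{\tilde w}\Big|&\le C\eps^2\|w_1\|_{L^2_yL^\infty_\zeta}\|\partial_\zeta w_2\|_2\|\tilde w\|_{L^\infty_yL^2_\zeta}\le C\eps^{3/2}.\qedhere
\end{align*}
\end{proof}

So only the interactions with mean flows survive in the limit.

\subsection*{The primary branch: proof of Proposition~\ref{primary}}

A field in the Taylor class has the form $(u,v+\Theta(y),w)$ with $q=(u,v)\in H^0_\eps$. The mean of the first equation in \eqref{scaled} only determines $\mean p$. With $\Theta=r\Gamma$, the mean of the second is $(r^3\Gamma')'=(r^2\mean{uv})'$. Hence
\[
\Gamma'=\frac{\mean{uv}}{r}-\frac{C_q}{r^3},\qquad C_q=\frac{\int_0^{y_*} r^{-1}\mean{uv}\,dy}{\int_0^{y_*} r^{-3}\,dy}=O(\delta)\|q\|^2,
\]
and therefore
\begin{equation}\label{Theta}
\|\Theta\|_\infty\le C\|q\|^2,\qquad \|\Theta'+\delta\Theta/r-\mean{uv}\|_\infty\le C\delta\|q\|^2 .
\end{equation}
The mean flow adds $\iint u(\Theta'+\delta\Theta/r)\tilde v-2\delta\alpha\Theta v\tilde u/r$ to the weak equation for $q$. By \eqref{conv} and \eqref{Theta} this equals $\frac12\int(Pq)^3P\tilde q\,dy$ up to a negligible term. With Lemmas~\ref{linear} and~\ref{trilinear}, the steady problem becomes
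\[
q=S_\eps\big(\rho A-\tfrac12A^3\big)+\mathcal E_\eps(\rho,q),\qquad A=Pq .
\]
Here $\mathcal E_\eps$ is a polynomial map of fixed degree that vanishes at $q=0$. It tends to zero uniformly on bounded sets, and hence so do its derivatives. For bounded $(\rho,A)$ we solve the first equation by contraction and obtain $q=q_\eps(\rho,A)$. The problem reduces to
\begin{equation}\label{reduced}
A=K_\eps(\rho,A):=Pq_\eps(\rho,A),
\end{equation}
where $K_\eps(\rho,0)=0$ and $K_\eps\to K_0=S_0(\rho A-\frac12A^3)$ in $C^2$ on bounded subsets of $\R\times H$. The equation $A=K_0(\rho,A)$ is \eqref{V}.

Since $V_\rho$ is nondegenerate, the implicit function theorem gives locally unique nondegenerate solutions of \eqref{reduced} for $\rho\in I$ and small $\eps$. They define $\bu(k,\rho)$, whose mean-free part $q_0$ satisfies
\begin{equation}\label{base}
\|q_0\|\le C,\qquad Pq_0\to V_\rho\ \text{ in }H,\quad\text{uniformly for }\rho\in I .
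\end{equation}
The eliminations above preserve nondegeneracy. So the analytic implicit function theorem, applied to \eqref{NS} in the variables $(r,\zeta)$, shows analyticity in $(k,\rho)$. Local uniqueness gives the last assertion of the proposition.

To reach the Couette flow, write $A=s\hat A$ with $\int\hat A\varphi=1$ and consider $\hat A-s^{-1}K_\eps(\rho,s\hat A)=0$. These maps converge in $C^1$, also across $s=0$. The limit arc is parametrized by $s=\int V_\rho\varphi\ge0$, and the derivative in $(\rho,\hat A)$ is invertible along it. At $s=0$ this holds because $\rho_0$ is simple, and for $s>0$ because $V_\rho$ is nondegenerate and $ds/d\rho>0$. So every compact piece of the arc persists. Its solutions with $s>0$ have $Pq\neq0$ and thus minimal period $2\pi/k$.

It remains to exclude earlier degeneracies. For $0\le T\le\eps^{-2}$ the quadratic form of the linearization at the Couette flow is affine in $T$ and positive at both ends, by Lemma~\ref{linear}. For bounded $\rho\ge0$ we have $\partial_AK_\eps(\rho,0)\to\rho S_0$. So the first degeneracy is the locally unique one near $\rho_0$. \qed

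\subsection*{The wavy spectrum: proof of Proposition~\ref{spectrum}}

Let $(u_0,v_0+\Theta,w_0)$ be the Taylor vortex and $V=V_\rho$. A wavy mode has the form $e^{\lambda\tau+in\theta}(u,v,w+U(y))$ with $q=(u,v)\in H^n_\eps$. Assume $\Real\lambda\ge0$. The mean of the linearized third equation, written in divergence form, is
\begin{multline}\label{meanU}
\Big(\lambda-in\kappa Y+\frac{in\delta\sqrt\alpha\,\Theta}{r}+\frac{\delta^2n^2}{r^2}\Big)U-\frac{(rU')'}{r}\\
=-\frac{(r\mean{u_0w+uw_0})'}{r}-\frac{in\delta\sqrt\alpha}{r}\mean{v_0w+vw_0}.
\end{multline}
Test with $rU$, take the real part and use $\|U\|_\infty\le C\eps^{-1}\|U'\|_2$. This shows that the Dirichlet problem \eqref{meanU} has a unique solution, holomorphic in $\lambda$, with $\|U'\|_2\le C\|q\|$ uniformly for $\Real\lambda\ge0$.

By \eqref{linpart}, Lemma~\ref{trilinear}, \eqref{Theta} and \eqref{base}, the mean-free equations read
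\begin{multline}\label{fluct}
\fa_\eps(q,\tilde q)+\lambda M(q,\tilde q)=\int\big(\rho-\tfrac12V^2\big)Pq\,\ov{P\tilde q}\,dy\\
-\iint U\big(\partial_\zeta u_0\,\ov{\tilde u}+\partial_\zeta v_0\,\ov{\tilde v}\big)+o(1)\|q\|\|\tilde q\|,
\end{multline}
uniformly in $\lambda$. The terms with $U$ in the third equation are part of the error, since they carry the factor $\eps^2$.

We first bound $\lambda$. Put $M_0=\iint|u|^2+|v|^2+\eps^2|w|^2$, so that $M(q,q)=(1+o(1))M_0$. As $|U|\le C\sqrt y\,\|q\|$, the right side of \eqref{fluct} for $\tilde q=q$ is at most $C\|q\|M_0^{1/2}+o(1)\|q\|^2$ in modulus. Taking absolute values gives $|\lambda|M_0\le C\|q\|^2$. Taking real parts then gives $\|q\|^2\le CM_0$. Hence $|\lambda|\le C$ for every eigenvalue with $\Real\lambda\ge0$.

Next take bounded sequences $\lambda,q,\tilde q$ with $\lambda$ convergent, $Pq\rightharpoonup B$ and $P\tilde q\rightharpoonup\tilde B$. By \eqref{conv}, $\mean{u_0w+uw_0}\rightharpoonup\frac12(VB'-V'B)$ in $L^2$. So the solution of \eqref{meanU} converges locally uniformly to $U[\lambda,B]$, and
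\[
-\iint U\big(\partial_\zeta u_0\,\ov{\tilde u}+\partial_\zeta v_0\,\ov{\tilde v}\big)\to2\int V\,U[\lambda,B]\,\ov{\tilde B}\,dy .
\]
Here the tails are uniformly small, because $\partial_\zeta u_0,\partial_\zeta v_0$ converge in $L^2$ while $\sqrt y\,\tilde u,\sqrt y\,\tilde v$ are bounded in $L^2$. Thus, for bounded $\lambda$, equation \eqref{fluct} has the form $q=S_\eps N(\lambda)Pq+\mathcal E_\eps(\lambda)q$, with $N$ from \eqref{N} and $\|\mathcal E_\eps(\lambda)\|\to0$ uniformly. So $\lambda$ is an eigenvalue if and only if $I-K_\eps(\lambda)$ is singular on $H$, where now
\[
K_\eps(\lambda)=P(I-\mathcal E_\eps(\lambda))^{-1}S_\eps N(\lambda)\to K_0(\lambda)=S_0N(\lambda).
\]
These operators are compact and holomorphic for $\Real\lambda>0$. The convergence is in norm, uniformly on compact subsets of $\Real\lambda\ge0$. The equation $B=K_0(\lambda)B$ is \eqref{W}, so the first assertion follows.

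For the second, $I-K_0(\lambda)$ is invertible for large real $\lambda$ by \eqref{Ubound}. By the analytic Fredholm theorem an eigenvalue $\lambda_0$ with $\Real\lambda_0>0$ is isolated, so $(I-K_\eps)^{-1}$ is uniformly bounded on a small circle around it. If it had no pole inside along a sequence $\eps\to0$, it would be uniformly bounded at $\lambda_0$ by the maximum principle. Then $I-K_0(\lambda_0)$ would be invertible, a contradiction. \qed

\section{Appendix A: Proof of Theorem~\ref{abstract}}

Write $p=(\rho,c)$. Let $p_*$ be one of the finitely many points at which $L_1(\rho)+ic$ is singular, and let $E$ be the generalized kernel of $F_x(\rho_*,0)+c_*\partial$. It is finite dimensional, and $E=\bigoplus_{j\ge1}E_j$ by (A2). A Lyapunov--Schmidt reduction with the spectral projection turns \eqref{RW} near $(p_*,0)$ into $f(p,z)=0$. Here $f$ is smooth and equivariant, $z$ and $f(p,z)$ lie in $E$, and $f(p,0)=0$. We have $f_z(p,0)=\bigoplus M_j(p)$, where $M_j$ is a Schur complement of $L_j(\rho)+ijc$. So $\det M_j$ is holomorphic in $c$, and its zeros correspond, with multiplicity, to the eigenvalues $-ijc$ of $L_j(\rho)$.

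By (A2), $M_j(p)$ is invertible for odd $j$ and real $p\ne p_*$ near $p_*$. Let $d_j$ be the winding number of $\det M_j$ around $p_*$. By the argument principle, $d_1$ is, up to a fixed sign, the net number of eigenvalues of $L_1(\rho)$ that cross $i\R$ at $-ic_*$ as $\rho$ passes $\rho_*$. The number of unstable eigenvalues is zero at $\rho_-$ and positive near $\rho_+$. So we may choose $p_*$ with $\rho_*\in(\rho_-,\rho_+)$ and $d_1\ne0$.

Let $j_0$ be the largest odd $j$ with $d_j\neq0$. We restrict $f$ to the invariant subspace $\bigoplus_{j_0\mid j}E_j$ and divide all weights by $j_0$, which preserves their parity. So we may assume that $d_1\ne0$ and that $d_j=0$ for all other odd $j$.

Let $D$ be a small closed disc around $p_*$ and $S\subset E$ a sphere whose radius is small depending on $D$. It suffices to show that $f$ has a zero on $D\times S$. Suppose it has none. Split $z=(z_o,z_e)$ and $f=(f_o,f_e)$ into odd and even weights. Equivariance under the half turn gives $f_o=0$ for $z_o=0$, and hence
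\[
f_o(p,z)=M_o(p)z_o+O(|z||z_o|).
\]
So on $\partial D\times S$ the linear homotopy from $f$ to $(M_o(p)z_o,f_e(p,z))$ has no zero: its first component is nonzero if $z_o\ne0$, and its second is nonzero if $z_o=0$. For the same reason we can then move $p$ to $p_*$ in $f_e$. Thus $f|_{\partial D\times S}$ is homotopic, through equivariant maps without zeros, to
\[
(M_o(p)\oplus I)\,\sigma(z),\qquad \sigma(z)=(z_o,f_e(p_*,z))\neq0 .
\]

Glue two copies of $D\times E$ along $\partial D$ by $M_o\oplus I$. This gives a complex vector bundle $\bigoplus\mathcal V_j$ over $S^2$. With a generator $\mathsf y$ of $H^2(S^2)$ we have $c_1(\mathcal V_1)=d_1\mathsf y$ and $c_1(\mathcal V_j)=0$ for $j\ne1$. The maps $f$ and $\sigma$, joined by the homotopy, give a nowhere vanishing equivariant section over $S^2\times S$.

Let $j_1,\dots,j_N$ be the weights of $E$. Pull the section back by the normalization of $(\xi_l)\mapsto(\xi_l^{j_l})$, which is an equivariant map $S^{2N-1}\to S$. We obtain a nowhere vanishing section of $\bigoplus\mathcal V_j\otimes\mathcal O(j)$ over $S^2\times\C P^{N-1}$. But with $\mathsf x=c_1(\mathcal O(1))$ and $\mathsf x^N=0$, the top Chern class of this bundle is
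\[
j_1\cdots j_N\;d_1\,\mathsf x^{N-1}\mathsf y\ne0 .
\]
This is a contradiction. \qed

\section{Appendix B: Proof of Lemma~\ref{limitspec} (ii)}

Put $h=\rho^{-3/2}$, $s=\sqrt\rho\,y$ and $\xi=h^{1/3}s$. Primes now denote $d/ds$, except on functions of $\xi$. Write $V_\rho=\sqrt{2\rho}\,\psi(s)$ and $g=\psi'/\psi$, so that
\[
3\psi''+(1-hs-\psi^2)\psi=0 .
\]

\begin{lem}\label{profile}
As $h\to0$ the following holds.
\begin{itemize}
\item[(i)] $0<\psi\le\tanh(s/\sqrt6)$.
\item[(ii)] $|g|\le C(1-\psi+hs)$ for $1\le s\le1/(4h)$.
\item[(iii)] $h^{-2/3}(1-\psi)\to\xi/2$ and $h^{-1/3}g\to0$, locally uniformly for $\xi>0$.
\end{itemize}
\end{lem}

\begin{proof}
The function in (i) is a supersolution. On every interval $[s_0,s_0+12]\subset[0,1/(2h)]$ the function $\frac12\sin(\pi(s-s_0)/12)$ is a subsolution. So $\psi\ge c>0$ on $[1,1/(4h)]$. The function $\phi=1-\psi\ge0$ solves
\[
3\phi''=\psi(1+\psi)\Big(\phi-\frac{hs}{1+\psi}\Big).
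\]
Thus $|\phi''|\le C(\phi+hs)$. Since $\phi\ge0$, Harnack's inequality and the gradient estimate on $[s-1,s+1]$ give $|\phi'|\le C(\phi+hs)$, which proves (ii). For $\xi$ in a compact subset of $(0,\infty)$, apply the maximum principle on $[s-h^{-1/6},s+h^{-1/6}]$. Up to $O(\exp(-ch^{-1/6}))$, the value $\phi(s)$ lies between the extrema of $hs/(1+\psi)$ on this interval. This gives first $\psi\to1$ and then (iii).
\end{proof}

\noindent\emph{Step 1: Reformulation.} Let $\gamma=\sqrt6-2$, so that $(2+\sqrt6)\gamma=2$. We look for $\lambda=\gamma^2\rho+\nu$ with $\nu$ bounded, and put
\[
\sigma=(\lambda-iay)/\rho=\gamma^2+h^{2/3}(\nu-ia\xi).
\]
Replace $U$ by $\sqrt{\rho/2}\,U$, and let $G=B'-gB$ and $D=\partial_s+g$. Then \eqref{W} becomes
\begin{equation}\label{W2}
2\sigma B=3DG+2\psi U,\qquad \sigma U=U''-\psi DG .
\end{equation}
We take $x=(G,U)$ as the unknown and \emph{define} $B$ by the first equation. Applying $\partial_s-g$ to that equation leads to the weak problem $\beta_\nu(x,\cdot)=0$, where
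\begin{align*}
\beta_\nu(x,\tilde x)&=h^{-1/3}Q(x,\tilde x)+2\int(\nu-ia\xi)\big(G\ov{\tilde G}+U\ov{\tilde U}\big)d\xi-2iah^{1/3}\int B\ov{\tilde G}\,d\xi,\\
Q(x,\tilde x)&=\int3DG\,\ov{D\tilde G}+2U'\ov{\tilde U'}+2\gamma^2\big(G\ov{\tilde G}+U\ov{\tilde U}\big)-2\psi\big(U'\ov{\tilde G}+G\ov{\tilde U'}\big)\,ds .
\end{align*}
Put $\gamma_1=\sqrt{2/3}\,\gamma$, $r_1=U'-\gamma G$ and $r_2=DG+\gamma_1U$. Using $\psi DG=(\psi G)'$, an integration by parts and the choice of $\gamma$, we find
\begin{multline}\label{squares}
Q(x,\tilde x)=\int2r_1\ov{\tilde r_1}+3r_2\ov{\tilde r_2}\\
+(1-\psi)\Big[2\gamma\big(U'\ov{\tilde G}+G\ov{\tilde U'}\big)-\sqrt6\gamma\big(DG\,\ov{\tilde U}+U\ov{D\tilde G}\big)\Big]ds .
\end{multline}
With $\mathsf e=3|DG|^2+2|U'|^2+2\gamma^2|x|^2$ this gives
\[
Q(x,x)=\int\psi\big(2|r_1|^2+3|r_2|^2\big)+(1-\psi)\mathsf e\,ds\ \asymp\ \int|r_1|^2+|r_2|^2+(1-\psi)\mathsf e\,ds .
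\]
We work in the completion of $C_c^\infty(0,\infty)^2$ under
\[
\|x\|_h^2=h^{-1/3}Q(x,x)+\int\xi|x|^2d\xi .
\]
For fixed $h$ this is equivalent to $\int|DG|^2+|U'|^2+(1+s)|x|^2\,ds$, and $|G|\le C\sqrt s\,\|DG\|_2$ near $0$. So the space embeds compactly into $L^2$. The form $h^{-1/3}Q-2ia\int\xi|x|^2d\xi$ is coercive after multiplication by $e^{i\pi/4}$, and the rest of $\beta_\nu$ is compact. Hence $\beta_\nu$ is Fredholm of index zero and holomorphic in $\nu$.

Suppose $x\ne0$ lies in its kernel. The equation for $U$ is the second one in \eqref{W2}. The equation for $G$ reads
\[
2\sigma G-2iahB=(\partial_s-g)(2\sigma B)=2\sigma(B'-gB)-2iahB,
\]
so $G=B'-gB$ and \eqref{W} holds. We have $\sigma B\in L^2$, so $(1+s)B\in L^2$, and then $B\in H^2$ by \eqref{W}. Since $g\sim1/s$ at $0$ and $G\in L^2$, we get $B(0)=0$. Also $B\ne0$, since otherwise $G=U=0$. So it suffices to find a bounded $\nu$ for which $\beta_\nu$ has a kernel.

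\medskip

\noindent\emph{Step 2: Compactness.} Let $\ell=\pm\ell_0$ with $\ell_0=\sqrt{\gamma\gamma_1}$. The two functions
\[
Z_\ell=\tfrac12e^{-i\ell s}\big(U-i\gamma G/\ell\big)
\]
determine $x$ through $U=\sum_\ell Z_\ell e^{i\ell s}$ and $G=\sum_\ell(i\ell/\gamma)Z_\ell e^{i\ell s}$. They satisfy
\begin{equation}\label{envelope}
2\,\partial_\xi Z_\ell=h^{-1/3}e^{-i\ell s}\Big(r_1-\frac{i\gamma}{\ell}(r_2-gG)\Big).
\end{equation}
Let $\|x\|_h\le1$. By Lemma~\ref{profile}~(ii), the right side is bounded in $L^2(d\xi)$ on $1\le s\le1/(4h)$. By Lemma~\ref{profile}~(i), $\int_0^2|x|^2ds\le Ch^{1/3}$, so $|Z_\ell|\le Ch^{1/6}$ at some $s\in[1,2]$. The weight $\xi$ controls the tails. It follows that $\int\mathsf e\,d\xi\le C$, and that along a subsequence $h\to0$ the $Z_\ell$ converge in $L^2(d\xi)$ to functions $F_\ell\in H$. In particular the last term of $\beta_\nu$ is $O(h^{1/3})\|x\|_h\|\tilde x\|_h$, and for small $h$ and bounded $\nu$
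\begin{equation}\label{garding}
\|x\|_h^2\le C|\beta_\nu(x,x)|+C\int|x|^2d\xi .
\end{equation}

\medskip

\noindent\emph{Step 3: The limit equation.} Suppose in addition that $\nu$ converges and that
\begin{equation}\label{forced}
\beta_\nu(x,\tilde x)=\int f_h(\xi)\,e^{i\ell_0s}\,\ov{\tilde U}\,d\xi\quad\text{for all }\tilde x,\qquad f_h\to f\text{ in }L^2 .
\end{equation}
Fix $\ell$, and let $p_1,p_2$ be weak limits in $L^2(d\xi)$ of $h^{-1/3}e^{-i\ell s}r_1$ and $h^{-1/3}e^{-i\ell s}r_2$. By \eqref{envelope} and Lemma~\ref{profile}~(iii), $2F_\ell'=p_1-i\gamma p_2/\ell$. Let $\chi\in C_c^\infty(0,\infty)$. Testing with $\tilde G=0$, $\tilde U=h^{1/3}\chi(\xi)e^{i\ell s}$ and using \eqref{squares} gives $3\gamma_1p_2=2i\ell p_1$. Hence
\[
2F_\ell'=\Big(1+\frac{2\gamma}{3\gamma_1}\Big)p_1 .
\]
Now test with $\tilde U=\chi(\xi) e^{i\ell s}$ and $\tilde G=i\ell\tilde U/\gamma$. Then $h^{-1/3}\tilde r_1=\chi'e^{i\ell s}$ and $h^{-1/3}\tilde r_2=(i\ell/\gamma)\chi'e^{i\ell s}+o(1)$. So the first two terms of \eqref{squares} contribute
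\[
\int\big(2p_1-3i\ell p_2/\gamma\big)\ov{\chi'}\,d\xi=4\int p_1\ov{\chi'}\,d\xi
\]
to the limit of $\beta_\nu$. In the square bracket of \eqref{squares} we may replace $U'$ by $\gamma G$ and $DG$ by $-\gamma_1U$, and likewise for $\tilde x$. The bracket becomes $4\gamma^2(G\ov{\tilde G}+U\ov{\tilde U})$. By Lemma~\ref{profile}~(iii) and the Riemann--Lebesgue lemma we arrive at
\begin{equation}\label{airy}
-dF_\ell''+\big(\nu+(\gamma^2-ia)\xi\big)F_\ell=\begin{cases}d_0f,&\ell=\ell_0,\\0,&\ell=-\ell_0,\end{cases}
\end{equation}
with absolute constants $d,d_0>0$.

\medskip

\noindent\emph{Step 4: Conclusion.} The operator in \eqref{airy}, with form domain $H$, has compact resolvent. Let $b_0=((\gamma^2-ia)/d)^{1/3}$ be the principal root and let $a_1$ be a zero of the Airy function. Then $\Ai(b_0\xi+a_1)\in H$ solves the homogeneous equation for $\nu_0=(\gamma^2-ia)a_1/b_0$. So there is $f\in L^2$ for which \eqref{airy} has no solution at $\nu=\nu_0$. Let $\mathbb D$ be a closed disc around $\nu_0$ that contains no other eigenvalue.

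Suppose that along a sequence $h\to0$ the form $\beta_\nu$ has no kernel for any $\nu\in\mathbb D$. Then \eqref{forced} with $f_h=f$ has a solution $x_h(\nu)$, holomorphic in $\nu$. Its norm attains its maximum over $\mathbb D$ at some $\nu_h\in\partial\mathbb D$. If these maxima were unbounded, then Steps 2 and 3, applied to $x_h(\nu_h)/\|x_h(\nu_h)\|_h$, would give solutions of the homogeneous equations \eqref{airy} at a point of $\partial\mathbb D$. By \eqref{garding} they would not both vanish, which is impossible. So $x_h(\nu_0)$ is bounded, and its limit solves \eqref{airy} at $\nu_0$, contrary to the choice of $f$. Hence for every small $h$ there is $\nu\in\mathbb D$ for which $\beta_\nu$ has a kernel. \qed

\end{document}
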